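\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\Cyl}{Cyl}

\begin{document}

\title{Coarse medians, Helly graphs, and stable cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A coarse median is a ternary operation that behaves on finite sets, up to bounded error, like the median of a CAT(0) cube complex. We prove that every graph with a coarse median of finite rank is quasi-isometric to a Helly graph, equivariantly and compatibly with the median. Hence coarse median groups of finite rank are of type $F_\infty$, and they are semihyperbolic when the median is coarsely invariant. In rank one we construct finer walls. They show that every hyperbolic group admits globally stable cylinders, which answers a question of Rips and Sela, and that it acts on a finite product of quasi-trees with quasi-isometrically embedded orbits. The last two statements were known for residually finite hyperbolic groups.
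\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and main results}
A connected graph is \emph{Helly} if any balls that meet in pairs have a common vertex. Chalopin, Chepoi, Genevois, Hirai and Osajda \cite{CCGHO} developed the theory of groups acting on such graphs. One of their central ideas is that a Helly property with bounded error can be made exact. One adds a point for each pairwise intersecting family (\emph{Hellyfication}), and the coarse Helly property keeps the new points close to the old ones. The group then inherits the nonpositive curvature of the resulting graph.

We apply this idea to the \emph{coarse median spaces} of Bowditch \cite{Bow13}. Those of finite rank include hyperbolic spaces, finite-dimensional CAT(0) cube complexes, mapping class groups, and all hierarchically hyperbolic spaces. Bowditch showed that coarse median groups have at most quadratic Dehn function. It is natural to ask whether his axioms imply the stronger forms of nonpositive curvature seen in these examples, such as a bounded combing. To our knowledge this was known only under additional hypotheses.

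The balls of a coarse median space need not be coarsely Helly, as $\mathbb Z^3$ shows. We therefore Hellyfy the family of quasiconvex sets. The definitions used below are recalled in Section~\ref{s:prel}.

\begin{theorem}\label{t:main}
Let $G=(V,E)$ be a connected graph with a coarse median $\mu$ of finite rank. Let $\Gamma$ be a group, possibly trivial, acting on $G$ and coarsely preserving $\mu$. Then there exist a Helly graph $H$, a median algebra structure $m$ on its vertex set, and a map $\iota\colon V\to V(H)$ such that:
\begin{enumerate}
\item $\iota$ is a quasi-isometry;
\item $m$ is $1$-Lipschitz for the maximum metric on triples, and all balls of $H$ are convex for $m$;
\item $d_H\big(m(\iota x,\iota y,\iota z),\iota\mu(x,y,z)\big)\le1$ for all $x,y,z\in V$;
\item $\Gamma$ acts on $H$ by automorphisms preserving $m$, and $\iota$ is equivariant.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:groups}
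Let $\Gamma$ be a finitely generated group whose Cayley graph has a coarse median $\mu$ of finite rank. Then:
\begin{enumerate}
\item $\Gamma$ is quasi-isometric to an injective metric space, is combable, and is of type $F_\infty$.
\end{enumerate}
If, moreover, $\Gamma$ coarsely preserves $\mu$, then:
\begin{enumerate}\setcounter{enumi}{1}
\item $\Gamma$ acts metrically properly and coboundedly on an injective metric space;
\item $\Gamma$ is semihyperbolic; in particular, it has solvable conjugacy problem, its elements have finitely generated centralizers, and its polycyclic subgroups are virtually abelian;
\item $\Gamma$ has finitely many conjugacy classes of finite subgroups;
\item every $\mu$-quasiconvex subgroup of $\Gamma$ has bounded packing.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{t:main} uses all quasiconvex walls at once. For hyperbolic groups, the coarse median groups of rank one, we can do better and build finitely many orbits of walls that avoid one another. This gives our second result. A \emph{quasi-tree} is a graph quasi-isometric to a tree, and $(y|z)_x$ denotes the Gromov product.

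\begin{theorem}\label{t:hyp}
Let $\Gamma$ be a hyperbolic group and let $G$ be its Cayley graph for a finite generating set.
\begin{enumerate}
\item $\Gamma$ acts on finitely many quasi-trees so that the orbit map to their product is a quasi-isometric embedding.
\item There are constants $\theta,\kappa$ and sets $\Cyl(x,y)=\Cyl(y,x)\subseteq\Gamma$, for $x,y\in\Gamma$, such that:
\begin{itemize}
\item $\Cyl(gx,gy)=g\Cyl(x,y)$ for all $g\in\Gamma$;
\item $\Cyl(x,y)$ contains the vertices of each geodesic from $x$ to $y$ and lies in its $\theta$-neighborhood;
\item for all $x,y,z$, at most $\kappa$ vertices $p$ with $d(x,p)\le(y|z)_x$ belong to exactly one of $\Cyl(x,y)$ and $\Cyl(x,z)$.
\end{itemize}
\end{enumerate}
\end{theorem}

Item (1) is known as \emph{property (QT)}. Item (2) gives \emph{globally stable cylinders}; the usual definition allows a bounded number of exceptional balls of bounded radius.

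\subsection{Historical note and general context}
Bandelt and van de Vel \cite{BvdV} obtained Helly graphs by thickening median graphs, and Bowditch \cite{Bow20} proved a counterpart for median metric spaces of finite rank. The closest predecessor of Theorem~\ref{t:main} is the work of Haettel, Hoda and Petyt \cite{HHP}. They construct a metric with quasiconvex balls when intervals are uniformly quasi-isometric to cube complexes. For hierarchically hyperbolic spaces they prove that this metric is coarsely injective, using the hierarchy and a coarse Helly theorem for hyperbolic spaces \cite{CDV}. They also deduce the conclusions of Corollary~\ref{c:groups} for hierarchically hyperbolic groups. We need neither the hierarchy nor the hypothesis on intervals.

Several ingredients come from elsewhere. Petyt and Zalloum \cite{PZ} build coarsely injective spaces from systems of walls. Overlapping halfspaces appear in \cite{HW}, and the link between majority operations and the Helly property is classical \cite{JMP}. Lemma~\ref{l:hull} is essentially due to Bowditch \cite{Bow18b}. The new steps are Propositions~\ref{p:helly} and~\ref{p:split}, together with the observation that they suffice.

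Rips and Sela \cite{RS} constructed cylinders that are stable for a prescribed finite set of triangles, and asked whether globally stable ones exist. Lazarovich and Sageev \cite{LS} found them for cubulated hyperbolic groups. Petyt, Spriano and Zalloum \cite{PSZ} did so for residually finite hyperbolic groups. Property (QT) was established for residually finite hyperbolic groups by Bestvina, Bromberg and Fujiwara \cite{BBF}.

Our proof of Theorem~\ref{t:hyp} does not pass to finite index subgroups. Absorbing small sets into larger ones is a device familiar from the theory of Nagata dimension \cite{LSch}. Walls made of geodesics that avoid a given segment are close in spirit to \cite{BS}, and Cayley graphs that are quasi-trees were constructed by other means in \cite{Bal}.

\subsection{Discussion of consequences of main results}
The graph $H$ of Theorem~\ref{t:main} cannot always be locally finite. Indeed, Hughes and Valiunas \cite{HV} found a hierarchically hyperbolic group that is not biautomatic, while groups acting geometrically on locally finite Helly graphs are biautomatic \cite{CCGHO}.

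A hyperbolic group that is not residually finite has recently been announced \cite{OAI}. Such a group is not covered by \cite{BBF,LS,PSZ}, but it is covered by Theorem~\ref{t:hyp}.

\subsection{Organization of the article}
Section~\ref{s:prel} collects the facts we use about medians. Section~\ref{s:qc} proves the coarse Helly property and a separation property for quasiconvex sets. Theorem~\ref{t:main} and Corollary~\ref{c:groups} are proved in Section~\ref{s:hellyfication}. Section~\ref{s:hyp} proves Theorem~\ref{t:hyp}. It is logically independent of the preceding sections and does not use the Helly property.

\section{Preliminaries}\label{s:prel}

Graphs are connected, carry the path metric $d$, and are not assumed to be locally finite.

\subsection{Median algebras}
A \emph{median algebra} is a set with a ternary operation $\mu$ that is isomorphic to a subset of some $\{0,1\}^I$ closed under the majority operation. This class is defined by identities. The \emph{interval} $[a,b]$ is the set of all $\mu(a,b,x)$. A set is \emph{convex} if it contains the interval between any two of its points, and $\conv S$ is the smallest convex set containing $S$.

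A \emph{wall} is a partition into two non-empty convex sets, called \emph{halfspaces}. Two walls \emph{cross} if each halfspace of one meets each halfspace of the other. We use the following standard facts \cite{Rol,Bow13}.
\begin{itemize}
\item A point outside a non-empty convex set is separated from it by a wall.
\item Finitely many pairwise intersecting convex sets have a common point.
\item Intervals are convex, and $x\mapsto\mu(a,b,x)$ is a homomorphism onto $[a,b]$. If $u,v\in[a,b]$, then $\mu(u,v,\mu(a,b,x))=\mu(u,v,x)$.
\item The \emph{rank}, that is, the supremum of $j$ such that the cube $\{0,1\}^j$ embeds, equals the supremum of sizes of families of pairwise crossing walls.
\end{itemize}

Fix an integer $\nu\ge2$. Define iterated medians by
\[
P(x;s_1)=s_1,\qquad P(x;s_1,\dots,s_{j+1})=\mu\big(x,P(x;s_1,\dots,s_j),s_{j+1}\big).
\]
Clearly $P(x;s_1,\dots,s_j)\in\conv\{s_1,\dots,s_j\}$.

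\begin{lemma}\label{l:car}
In a median algebra of rank at most $\nu$, every $x\in\conv S$ satisfies $x=P(x;s_1,\dots,s_\nu)$ for some $s_1,\dots,s_\nu\in S$.
\end{lemma}

\begin{proof}
We may assume that $S$ is finite and minimal with $x\in\conv S$. Suppose $|S|\ge3$. For each $s\in S$ there is a halfspace containing $S\setminus\{s\}$ and not $x$. It does not contain $s$, since $x\in\conv S$. These walls pairwise cross, so $|S|\le\nu$.

List $S$ as $s_1,\dots,s_\nu$, with repetitions. A halfspace containing $P(x;s_1,\dots,s_\nu)$ and not $x$ would contain every $s_i$, and hence $x$. So no wall separates these two points.
\end{proof}

We order an interval $[u,v]$ by declaring $x\le y$ when $x\in[u,y]$. If this order is total, then the median of three points of $[u,v]$ is the middle one.

\begin{lemma}\label{l:thin}
Let $a\ne b$ in a median algebra of finite rank. There exist $u,v\in[a,b]$ such that $[u,v]$ is totally ordered and $\mu(u,v,a)\ne\mu(u,v,b)$.
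\end{lemma}

\begin{proof}
Work in the algebra $[a,b]$, of rank $j\ge1$. Choose an embedded $j$-cube and an edge $uv$ of it. For each of the other $j-1$ directions, choose a wall separating the ends of an edge in that direction. These walls pairwise cross, and they cross every wall separating $u$ from $v$.

Suppose $x,y\in[u,v]$ are incomparable. Take a wall separating $y$ from $[u,x]$ and a wall separating $x$ from $[u,y]$. Both separate $u$ from $v$, and the points $u,v,x,y$ show that they cross. This gives $j+1$ pairwise crossing walls, a contradiction.

Finally, a wall separating $u$ from $v$ separates $a$ from $b$. Hence it separates $\mu(u,v,a)$ from $\mu(u,v,b)$.
\end{proof}

\subsection{Coarse medians}
\begin{definition}[\cite{Bow13}]
A \emph{coarse median of rank at most $\nu$} on $G=(V,E)$ is a map $\mu\colon V^3\to V$ for which there are a constant $k$ and a function $h$ satisfying:
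\begin{itemize}
\item[(M1)] $d(\mu(x,y,z),\mu(x',y',z'))\le k\big(d(x,x')+d(y,y')+d(z,z')\big)+h(0)$;
\item[(M2)] for every non-empty $A\subseteq V$ with $|A|\le p$ there are a finite median algebra $\Pi$ of rank at most $\nu$ and maps $\pi\colon A\to\Pi$ and $\lambda\colon\Pi\to V$ such that, for $a\in A$ and $x,y,z\in\Pi$,
\[
d(a,\lambda\pi a)\le h(p),\qquad d\big(\lambda\mu(x,y,z),\mu(\lambda x,\lambda y,\lambda z)\big)\le h(p).
\]
\end{itemize}
A group $\Gamma$ acting on $G$ \emph{coarsely preserves} $\mu$ if $d(g\mu(x,y,z),\mu(gx,gy,gz))$ is bounded independently of $g\in\Gamma$ and $x,y,z\in V$. A set $C\subseteq V$ is \emph{$K$-quasiconvex} if $d(\mu(x,y,z),C)\le K$ for all $x,y\in C$ and $z\in V$.
\end{definition}

Until the end of Section~\ref{s:hellyfication} we fix such $G$ and $\mu$. By induction on the length of an iterated median expression $t$, its value on elements of $A$ is close to the $\lambda$-image of its value on their $\pi$-images. The error depends only on $t,p,k,h$. In particular, every identity of median algebras holds in $V$ up to a constant.

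\subsection{Asymptotic cones}
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$, vertices $o_n$, and scales $r_n\to\infty$. Let $\widehat Y$ be the set of all sequences in $V$, where $(x_n)$ and $(y_n)$ are identified if $\lim_\omega d(x_n,y_n)/r_n=0$. By the preceding paragraph, $\mu$ makes $\widehat Y$ a median algebra.

The \emph{asymptotic cone} $Y\subseteq\widehat Y$ consists of the classes at finite rescaled distance from $o=(o_n)$. It is a complete geodesic space. It is convex in $\widehat Y$, because $d(x,\mu(x,y,z))$ is at most $k\,d(x,y)$ plus a constant.

For non-empty sets $C_n\subseteq V$, let $\widehat C$ be the set of classes of sequences with $x_n\in C_n$. Then $\widehat C\cap Y$ is closed. If all $C_n$ are $K$-quasiconvex for one $K$, then $\widehat C$ is convex.

\begin{theorem}[{\cite[Theorem 2.3]{Bow13}, \cite[Theorem 6.9]{Bow18a}; see also \cite{Zei}}]\label{t:cone}
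The median algebra $Y$ has rank at most $\nu$. Its metric is bi-Lipschitz equivalent to a metric $\rho$ for which $x\in[a,b]$ if and only if $\rho(a,x)+\rho(x,b)=\rho(a,b)$.
\end{theorem}

In particular,
\begin{equation}\label{e:med}
2\rho(o,\mu(o,x,y))=\rho(o,x)+\rho(o,y)-\rho(x,y).
\end{equation}
The triangle inequality also gives $\rho(o,z)\le\rho(o,x)+\rho(o,y)$ for $z\in[x,y]$.

\section{Quasiconvex sets}\label{s:qc}

\subsection{Hulls}
For $S\subseteq V$, put
\[
\Hull(S)=S\cup\{P(x;s_1,\dots,s_\nu): x\in V,\ s_1,\dots,s_\nu\in S\}.
\]

\begin{lemma}\label{l:hull}
There is $K_0$ such that all singletons and all sets $\Hull(S)$ are $K_0$-quasiconvex.
\end{lemma}

\begin{proof}
For singletons, use the identity $\mu(x,x,z)=x$.

Let $y,y'\in\Hull(S)$ and $z\in V$. Then $q=\mu(y,y',z)$ is an iterated median expression in at most $2\nu$ points of $S$ and at most three other points. Apply (M2) to these points. In $\Pi$, the corresponding expression $\bar q$ lies in the convex hull of the images of the points of $S$. By Lemma~\ref{l:car}, $\bar q=P(\bar q;\pi s_1,\dots,\pi s_\nu)$ for some $s_i\in S$.

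The two sides of this equality belong to a finite list of expressions depending only on $\nu$. Hence $q$ is uniformly close to $P(q;s_1,\dots,s_\nu)\in\Hull(S)$.
\end{proof}

\subsection{Coarse Helly property}

\begin{lemma}\label{l:conehelly}
Let $(C_i)$ be a family of pairwise intersecting closed convex subsets of an asymptotic cone $Y$. If $\sup_i\rho(o,C_i)<\infty$, then $\bigcap_iC_i\neq\emptyset$.
\end{lemma}

\begin{proof}
Choose $b$ and points $c_i\in C_i$ with $\rho(o,c_i)\le b$. For a non-empty finite set $I$ of indices, put $C_I=\bigcap_{i\in I}C_i$. The convex set $\conv\{c_i:i\in I\}$ meets each $C_i$ with $i\in I$, so it meets $C_I$. By Lemma~\ref{l:car} and the inequality following \eqref{e:med}, it lies within distance $\nu b$ of $o$. Hence $s=\sup_I\rho(o,C_I)$ is finite.

Choose increasing finite sets $I_n$ with $\rho(o,C_{I_n})\to s$, and let
\[
D_n=\{x\in C_{I_n}:\rho(o,x)\le s+1/n\}.
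\]
These sets are closed and nested. Each of them meets every $C_i$, by the definition of $s$. For $x,y\in D_n$ we have $\mu(o,x,y)\in C_{I_n}$, so \eqref{e:med} gives
\[
\rho(x,y)\le2\big(s+1/n-\rho(o,C_{I_n})\big)\longrightarrow0.
\]
By completeness the $D_n$ have a common point, and it belongs to every $C_i$.
\end{proof}

Call a family $\cF$ of subsets of $V$ \emph{bounded} if $\sup_{C\in\cF}d(x,C)<\infty$ for some vertex $x$. Every finite family of non-empty sets is bounded.

\begin{proposition}\label{p:helly}
For every $K$ there is $R$ with the following property. If $\cF$ is a bounded family of pairwise intersecting $K$-quasiconvex sets, then some vertex is within distance $R$ of every member of $\cF$.
\end{proposition}

\begin{proof}
Otherwise there are such families $\cF_n$ with
\[
r_n:=\min_{x\in V}\ \max_{C\in\cF_n}d(x,C)\longrightarrow\infty.
\]
Let $o_n$ attain the minimum, and form the cone $Y$ with these basepoints and scales.

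Each sequence $C_n\in\cF_n$ gives a closed convex set $\widehat C\cap Y$, at rescaled distance at most $1$ from $o$. For two such sequences, the convex sets $\widehat C$, $\widehat{C'}$ and $Y$ pairwise intersect in $\widehat Y$, so they have a common point. By Lemma~\ref{l:conehelly}, one point $x=(x_n)\in Y$ lies in $\widehat C$ for \emph{every} sequence $C_n\in\cF_n$.

However, by the definition of $r_n$ we can choose $C_n\in\cF_n$ with $d(x_n,C_n)\ge r_n$. For this sequence $x\notin\widehat C$, a contradiction.
\end{proof}

\subsection{Splittings}
A \emph{splitting} is a pair $(A,B)$ of non-empty $K_0$-quasiconvex sets with $A\cup B=V$. The two sides may have a large overlap. This is what allows the constant $K_0$ to remain fixed in the next statement.

\begin{proposition}\label{p:split}
For all $K$ and $R$ there is $D$ with the following property. If $C\ne\emptyset$ is $K$-quasiconvex and $d(a,C)\ge D$, then there are splittings $(A_1,B_1)$ and $(A_2,B_2)$ with
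\[
d(a,B_1)>R,\qquad d(A_1,B_2)>R,\qquad d(A_2,C)>R.
\]
\end{proposition}

\begin{proof}
Suppose that $(a_n,C_n)$ are counterexamples with $r_n:=d(a_n,C_n)\to\infty$. Form the cone $Y$ with basepoint $a=(a_n)$ and scales $r_n$. Then $\widehat C\cap Y\ne\emptyset$ and $a\notin\widehat C$.

Apply Lemma~\ref{l:conehelly} to the set $\widehat C\cap Y$ and the intervals $[a,c]$ with $c\in\widehat C\cap Y$. We get $b\in\widehat C\cap Y$ lying in all these intervals. Therefore $\widehat C\cap[a,b]=\{b\}$. For every $c\in\widehat C$, the point $\mu(a,b,c)$ lies in this intersection, so it equals $b$.

Take $u,v\in[a,b]$ as in Lemma~\ref{l:thin}, and consider the homomorphism
\[
\Phi\colon\widehat Y\to[u,v],\qquad\Phi(x)=\mu(u,v,x).
\]
It sends all of $\widehat C$ to $\Phi(b)\neq\Phi(a)$. Exchanging $u$ and $v$ if necessary, assume $\Phi(a)<\Phi(b)$.

The interval $[u,v]=\Phi(Y)$ is connected, and $\rho(u,\cdot)$ is strictly increasing on it. So there are $q_1,q_2\in[u,v]$ with
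\[
\Phi(a)<q_1<q_2<\Phi(b).
\]

Represent $u,v,q_i$ by sequences $u_n,v_n,q_{i,n}$. For $x\in V$, put
\[
\varphi_n(x)=\mu(u_n,v_n,x),\qquad\psi_{i,n}(x)=\mu(u_n,\varphi_n(x),q_{i,n}),
\]
and define
\[
S_{i,n}=\big\{x\in V:\ d(\psi_{i,n}(x),\varphi_n(x))\le d(\psi_{i,n}(x),q_{i,n})\big\}.
\]
For any $x=(x_n)\in\widehat Y$, the sequence $\psi_{i,n}(x_n)$ represents $\min\{\Phi(x),q_i\}$. Hence $\Phi(x)\le q_i$ if $x_n\in S_{i,n}$ for $\omega$-almost all $n$, and $\Phi(x)\ge q_i$ otherwise. Applying this to $a$ and $b$, we see that $S_{i,n}$ and its complement are non-empty for $\omega$-almost all $n$.

Let $A_{i,n}=\Hull(S_{i,n})$ and $B_{i,n}=\Hull(V\setminus S_{i,n})$. By Lemma~\ref{l:hull}, these pairs are splittings for $\omega$-almost all $n$. The sets $\{\Phi\le q_i\}$ and $\{\Phi\ge q_i\}$ are convex in $\widehat Y$. So the definition of $\Hull$ gives
\[
\widehat A_i\subseteq\{\Phi\le q_i\},\qquad\widehat B_i\subseteq\{\Phi\ge q_i\}.
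\]
Thus $a\notin\widehat B_1$, $\widehat A_1\cap\widehat B_2=\emptyset$ and $\widehat A_2\cap\widehat C=\emptyset$. It follows that the three distances in the statement exceed $R$ for $\omega$-almost all $n$, a contradiction.
\end{proof}

\section{Hellyfication}\label{s:hellyfication}

\subsection{The graph}
Let $\Gamma$ be as in Theorem~\ref{t:main}. Let $\cC$ be the family of all $\Gamma$-translates of non-empty $K_0$-quasiconvex sets. Since $\Gamma$ coarsely preserves $\mu$, all members of $\cC$ are $K$-quasiconvex for some $K\ge K_0$.

Choose $R\ge1$ satisfying Proposition~\ref{p:helly} for this $K$. We take $R$ so large that $\mu(x,y,z)$ is within $R$ of every member of $\cC$ containing two of $x,y,z$. Let $D$ be given by Proposition~\ref{p:split} for $K$ and $R$.

Let $\Omega$ be the set of subfamilies $\cF\subseteq\cC$ such that:
\begin{itemize}
\item[(i)] any two members of $\cF$ intersect;
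\item[(ii)] if $A,B\in\cC$ and $A\cup B=V$, then $A\in\cF$ or $B\in\cF$.
\end{itemize}
Write $\cF\approx\cF'$ if $d(A,B)\le R$ for all $A\in\cF$ and $B\in\cF'$. This relation is symmetric, and it is reflexive by (i). Join two distinct elements of $\Omega$ by an edge if they are related.

For $x\in V$, the family $\iota x=\{C\in\cC:x\in C\}$ belongs to $\Omega$. If $x$ and $y$ are adjacent, then $\iota x\approx\iota y$. So $\iota(V)$ lies in one connected component, which we call $H$.

\begin{lemma}\label{l:H}
The vertex set of $H$ is a median algebra under
\[
m(\cF_1,\cF_2,\cF_3)=\{C\in\cC: C\text{ belongs to at least two of the }\cF_i\}.
\]
The map $m$ is $1$-Lipschitz for the maximum metric, the balls of $H$ are convex, and $H$ is a Helly graph.
\end{lemma}

\begin{proof}
Any two subsets of $\{1,2,3\}$ of size two intersect. It follows that $m$ preserves (i). It also follows that $\cF_i\approx\cF_i'$ for $i=1,2,3$ implies
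\[
m(\cF_1,\cF_2,\cF_3)\approx m(\cF_1',\cF_2',\cF_3').
\]
Condition (ii) is preserved by the pigeonhole principle. So $m$ is a $1$-Lipschitz majority operation on $\Omega$.

Suppose that $\cF_1$ and $\cF_2$ are within distance $r$ of $\cF$. Then $m(\cF_1,\cF_2,\cF_3)$ is within distance $r$ of $m(\cF,\cF,\cF_3)=\cF$. Hence $V(H)$ is closed under $m$, and balls are convex. In particular, finitely many pairwise intersecting balls have a common vertex.

To pass to arbitrary families, give $\{0,1\}^{\cC}$ the product topology. A failure of (i), of (ii), or of $\approx$ is witnessed by two members of $\cC$. So $\Omega$ is compact and $\approx$ is a closed relation. If $Z\subseteq\Omega$ is compact, then the set of elements related to some element of $Z$ is compact. By induction on the radius, all balls are compact. The finite Helly property therefore implies the full one.
\end{proof}

\subsection{The quasi-isometry}
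Say that a vertex $x\in V$ \emph{locates} $\cF\in\Omega$ if $d(x,C)\le R$ for all $C\in\cF$. In that case $\iota x\approx\cF$. Clearly $x$ locates $\iota x$.

\begin{lemma}\label{l:locate}
Suppose that $x$ locates $\cF$ and that $\cF\approx\cF'$. Then some vertex locates $\cF'$, and every such vertex $x'$ satisfies $d(x,x')<D$.
\end{lemma}

\begin{proof}
Let $C\in\cC$ satisfy $d(x,C)\ge D$. Take the splittings of Proposition~\ref{p:split} for $x$ and $C$. Since $d(x,B_1)>R$, we have $B_1\notin\cF$, and so $A_1\in\cF$. Since $d(A_1,B_2)>R$, we have $B_2\notin\cF'$, and so $A_2\in\cF'$. Thus
\begin{equation}\label{e:far}
d(x,C)\ge D\quad\Longrightarrow\quad\text{some member of $\cF'$ is at distance greater than $R$ from $C$.}
\end{equation}
By (i) and \eqref{e:far}, every member of $\cF'$ is within $D$ of $x$. So $\cF'$ is bounded, and Proposition~\ref{p:helly} gives a vertex locating it. If $x'$ locates $\cF'$, then \eqref{e:far} with $C=\{x'\}$ shows that $d(x,x')<D$.
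\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Lemma~\ref{l:H} shows that $H$ is Helly and proves (2).

Apply Lemma~\ref{l:locate} along paths starting in $\iota(V)$. Every vertex of $H$ is then located, and so is within distance $1$ of $\iota(V)$. The map $\iota$ is injective, since $\cC$ contains the singletons. For $x\ne y$, the same lemma applied along a geodesic of $H$ gives the second inequality in
\[
d_H(\iota x,\iota y)\le d(x,y)\le D\,d_H(\iota x,\iota y).
\]
This proves (1).

Each member of $m(\iota x,\iota y,\iota z)$ contains two of $x,y,z$. By the choice of $R$, the vertex $\mu(x,y,z)$ locates this family, which gives (3). Finally, $\Gamma$ permutes $\cC$ and preserves all the definitions, which gives (4).
\end{proof}

\subsection{Properties of coarse median groups}

\begin{proof}[Proof of Corollary~\ref{c:groups}]
Apply Theorem~\ref{t:main} to the Cayley graph. A Helly graph is at finite Hausdorff distance from its injective hull $X$ \cite[Subsection~3.3]{CCGHO}, and its automorphisms extend to isometries of $X$. So $\Gamma$ is quasi-isometric to $X$. When $\Gamma$ coarsely preserves $\mu$, the quasi-isometry is equivariant, which proves (2).

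By \cite[Proposition~3.8]{Lang}, $X$ has an isometry-invariant family of constant speed geodesics $\sigma_{xy}\colon[0,1]\to X$ with
\[
d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y').
\]
Reparametrize them by arc length and pull them back to $\Gamma$. We obtain a bounded quasi-geodesic bicombing. Combable groups are of type $F_\infty$ \cite{Alo}, which completes (1).

In the equivariant case, pull back the paths starting at the identity and translate them. The resulting bicombing is invariant and bounded, so $\Gamma$ is semihyperbolic. The other assertions of (3) hold for all semihyperbolic groups \cite{AB}.

A finite subgroup fixes a point of $X$ \cite[Proposition~1.2]{Lang}. By (2), it is therefore conjugate into a fixed finite subset of $\Gamma$. This proves (4).

For (5), we must bound the number of cosets of a quasiconvex subgroup that are pairwise within a given distance $r$. The $r$-neighborhoods of the cosets are uniformly quasiconvex, by (M1) and the coarse invariance of $\mu$. By Proposition~\ref{p:helly}, any finite collection of such cosets meets one ball whose radius depends only on $r$ and the subgroup. The size of this ball is the required bound.
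\end{proof}

\section{Hyperbolic groups}\label{s:hyp}

Let $G$ be a Cayley graph of a hyperbolic group $\Gamma$, and let $\beta(r)$ be the size of a ball of radius $r$. Recall that $(x|y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$. Fix an integer $\delta\ge1$ with
\[
(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta
\]
for all vertices. By repeated halving, for $n\ge1$,
\begin{equation}\label{e:chain}
(x_0|x_n)_p\ge\min_{i<n}\,(x_i|x_{i+1})_p-\delta\lceil\log_2n\rceil.
\end{equation}

Put $c=26\delta$. Choose an integer $M$ so large that
\begin{equation}\label{e:M}
M\ge c+\delta\lceil\log_2(4N+1)\rceil,\qquad\text{where }N=2\beta(c+4\delta)(M+c)+1.
\end{equation}
This is possible because $N$ is linear in $M$. Let $L=2M+c$, and let $W$ be the finite set of elements of $\Gamma$ of length $L$.

\subsection{Chains of marks}
Fix $w\in W$. A \emph{$w$-mark} is a pair $(g,e)$ of vertices with $g^{-1}e\in\{w,w^{-1}\}$. A pair $(p,y)$ \emph{crosses} this mark if
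\[
d(p,g)+L+d(e,y)\le d(p,y)+c.
\]
The \emph{depth} of the mark, seen from $p$, is $t=d(p,e)$. If $(p,y)$ crosses $(g,e)$, then the triangle inequality gives
\begin{equation}\label{e:mark}
(e|y)_p\ge t-\tfrac c2,\qquad(g|y)_p\ge d(p,g)-\tfrac c2,\qquad t-L\le d(p,g)\le t-L+c.
\end{equation}
In particular, $t\ge L-c=2M$ and $d(p,y)\ge t-c/2$.

A \emph{chain at $p$} consists of vertices $y_0,\dots,y_n$ and $w$-marks $\tau_0,\dots,\tau_n$ such that:
\begin{itemize}
\item $(p,y_i)$ crosses $\tau_i$ for every $i$;
\item for every $i<n$, either $d(y_i,y_{i+1})\le1$, or $(p,y_{i+1})$ also crosses $\tau_i$.
\end{itemize}
Let $t_i$ be the depth of $\tau_i$. In both cases \eqref{e:mark} gives
\begin{equation}\label{e:step}
(y_i|y_{i+1})_p\ge t_i-\tfrac c2-\delta.
\end{equation}
The next lemma improves on \eqref{e:chain}: the loss does not depend on the length of the chain.

\begin{lemma}\label{l:chain}
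Every chain at $p$ satisfies $(y_0|y_n)_p\ge t-M$, where $t=\min_it_i$.
\end{lemma}

\begin{proof}
We use induction on $n$. The case $n=0$ follows from $d(p,y_0)\ge t-c/2$. Call an index $i$, or its mark $\tau_i=(g_i,e_i)$, \emph{shallow} if $t_i<t+M$.

We first show that the chain has at most $N$ distinct shallow marks. Let $i<n$ be shallow. By \eqref{e:mark},
\[
t-L\le d(p,g_i)<t+M-L+c=t-M.
\]
By induction, $(y_0|y_i)_p\ge t-M$. Together with \eqref{e:mark}, this yields $(g_i|y_0)_p\ge d(p,g_i)-c/2-\delta$.

Fix a geodesic from $p$ to $y_0$, and let $q$ be its vertex with $d(p,q)=d(p,g_i)$. Then $(g_i|q)_p\ge d(p,g_i)-c/2-2\delta$, that is, $d(g_i,q)\le c+4\delta$. There are at most $L-M=M+c$ choices for $q$, and $g_i$ determines $\tau_i$ up to two choices. Adding one for $\tau_n$, we get the bound $N$.

Now cut $\{0,\dots,n\}$ into consecutive blocks, as follows. If the first unused index $i$ is shallow, its block ends at the last index $j$ with $\tau_j=\tau_i$. Otherwise its block is the maximal run of non-shallow indices starting at $i$. There are at most $N$ blocks of the first kind, and at most $N+1$ of the second.

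For a block $\{i,\dots,j\}$ of the first kind, $(p,y_i)$ and $(p,y_j)$ cross the same mark. Hence $(y_i|y_j)_p\ge t-c/2-\delta$. A block of the second kind is a proper subchain, since some index is shallow, and all its depths are at least $t+M$. By induction it satisfies $(y_i|y_j)_p\ge t$. Consecutive blocks are linked by \eqref{e:step}.

We have joined $y_0$ to $y_n$ in at most $4N+1$ steps, each with Gromov product at least $t-c$. The lemma follows from \eqref{e:chain} and \eqref{e:M}.
\end{proof}

\subsection{Quasi-trees}
Let $T_w$ be the graph with vertex set $\Gamma$ in which distinct $x,y$ are adjacent if $(x,y)$ crosses no $w$-mark. This relation is symmetric and $\Gamma$-invariant. It holds whenever $d(x,y)<L-c$. So $T_w$ is connected, and its metric satisfies $d_w\le d$.

If $x,y$ are adjacent in $T_w$, then any two vertices of a $G$-geodesic between them are equal or adjacent in $T_w$. Indeed, a mark crossed by a subsegment is crossed by the whole segment.

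\begin{lemma}\label{l:qt}
The graph $T_w$ is a quasi-tree.
\end{lemma}

\begin{proof}
Let $p$ be a vertex of a $G$-geodesic $\gamma$ from $a$ to $b$, and let $\eta$ be any path in $T_w$ from $a$ to $b$. Replace each edge of $\eta$ by a $G$-geodesic. We obtain a $G$-path $y_0,\dots,y_n$ whose vertices are within $d_w$-distance $1$ of $\eta$.

If every $(p,y_i)$ crossed a $w$-mark, then Lemma~\ref{l:chain} would give $(a|b)_p\ge M$. But $(a|b)_p=0$. So $d_w(p,y_i)\le1$ for some $i$, and therefore $d_w(p,\eta)\le2$.

Apply this first to a $T_w$-geodesic $\alpha$ from $a$ to $b$. Consecutive vertices of $\gamma$ are within $2$ of vertices of $\alpha$ that are at most $5$ apart. Hence every vertex of $\alpha$ is within $5$ of $\gamma$, and so within $7$ of every path $\eta$ from $a$ to $b$. By Manning's bottleneck criterion \cite[Theorem~4.6]{Man}, this property of geodesics implies that $T_w$ is a quasi-tree.
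\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hyp}(1)]
By Lemma~\ref{l:qt} and the inequality $d_w\le d$, it suffices to show that
\begin{equation}\label{e:lower}
\sum_{w\in W}d_w(p,q)\ge\lfloor d(p,q)/L\rfloor.
\end{equation}
Choose $\lfloor d(p,q)/L\rfloor$ consecutive segments of length $L$ on a geodesic from $p$ to $q$. Each segment, from $g$ to $e$ say, has a type $g^{-1}e\in W$. Fix $w\in W$ and a $T_w$-geodesic $p=z_0,\dots,z_n=q$. All Gromov products in this proof are based at $p$. Put $s_j=(z_j|q)$, so that $s_0=0$ and $s_n=d(p,q)$.

Consider a segment of type $w$, with $d(p,g)=\sigma$. We claim that some $s_j$ lies in $(\sigma,\sigma+L)$. If not, there are consecutive vertices $z=z_j$ and $z'=z_{j+1}$ with $s_j\le\sigma$ and $s_{j+1}\ge\sigma+L$. Hyperbolicity gives
\[
(z|g)\ge s_j-\delta,\qquad(e|z')\ge\sigma+L-\delta,\qquad(z|z')\le s_j+\delta.
\]
The last inequality follows from $s_j\ge\min\{(z|z'),s_{j+1}\}-\delta$ and $L>\delta$. Therefore
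\[
d(z,g)+L+d(e,z')-d(z,z')=2\big(\sigma+L-(z|g)-(e|z')+(z|z')\big)\le6\delta\le c.
\]
So $(z,z')$ crosses the $w$-mark $(g,e)$, although $z$ and $z'$ are adjacent in $T_w$. This proves the claim.

The open intervals $(\sigma,\sigma+L)$ are disjoint, so there are at most $n=d_w(p,q)$ segments of type $w$. Summing over $w$ gives \eqref{e:lower}.
\end{proof}

\subsection{Stable cylinders}
Fix $p\in\Gamma$ and $w\in W$. Write $y\sim_{p,w}z$ if $(p,y)$ and $(p,z)$ cross a common $w$-mark of depth at least $L+M$. Let $U(p,w)$ be the smallest set that is closed under $\sim_{p,w}$ and contains every $y$ for which $pw$ lies on a geodesic from $p$ to $y$. Every vertex at distance at least $L$ from $p$ belongs to some $U(p,w)$.

If $y\in U(p,w)$, then $y$ is joined by $\sim_{p,w}$-steps to a vertex $y'$ with $(y'|pw)_p=L$. Either $y=y'$, or these steps form a chain at $p$. In the second case Lemma~\ref{l:chain} gives $(y|y')_p\ge L$. In both cases,
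\begin{equation}\label{e:U}
y\in U(p,w)\quad\Longrightarrow\quad(y|pw)_p\ge L-\delta.
\end{equation}

\begin{definition}
A vertex $p$ belongs to $\Cyl(x,y)$ if $d(p,x)<L$, or $d(p,y)<L$, or there are $w,w'\in W$ with
\begin{equation}\label{e:cyl}
x\in U(p,w),\qquad y\in U(p,w'),\qquad(pw|pw')_p\le2\delta.
\end{equation}
\end{definition}

\begin{proof}[Proof of Theorem~\ref{t:hyp}(2)]
Symmetry and equivariance are clear.

\smallskip\noindent\emph{Comparison with geodesics.}
Let $p$ lie on a geodesic from $x$ to $y$, at distance at least $L$ from both ends. Choose $w,w'\in W$ with $x\in U(p,w)$ and $y\in U(p,w')$. By \eqref{e:U},
\[
0=(x|y)_p\ge\min\{L-\delta,(pw|pw')_p\}-2\delta.
\]
Since $L>5\delta$, condition \eqref{e:cyl} holds.

Conversely, \eqref{e:cyl} and \eqref{e:U} give $2\delta\ge\min\{L-\delta,(x|y)_p\}-2\delta$. Hence
\begin{equation}\label{e:near}
(x|y)_p\le4\delta,\qquad\text{or equivalently}\qquad(p|y)_x\ge d(x,p)-4\delta.
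\end{equation}
On any geodesic from $x$ to $y$, the vertex at distance $\lfloor(p|y)_x\rfloor$ from $x$ is then within $7\delta$ of $p$. So we may take $\theta=L$.

\smallskip\noindent\emph{Stability.}
Fix $x,y,z$. Put $r=(y|z)_x$, and write $|p|=d(x,p)$. We count the vertices $p$ with $|p|\le r$ that lie in exactly one of $\Cyl(x,y)$ and $\Cyl(x,z)$.

Those with $|p|>r-L$ are within $L$ of one of two geodesic segments of length at most $3L$. So there are at most $2(3L+1)\beta(L)$ of them. Let $Q$ be the set of the others.

Let $p\in Q$. We have $d(p,x)\ge L$, since otherwise $p$ lies in both cylinders. Also $d(p,u)\ge|u|-|p|\ge L$ for $u\in\{y,z\}$. So membership of $p$ in either cylinder is decided by \eqref{e:cyl}. Hence, for some $w\in W$, the set $U(p,w)$ contains exactly one of $y$ and $z$. Let $Q_w$ be the set of $p\in Q$ with this property.

By \eqref{e:near} and hyperbolicity, every $p\in Q$ satisfies $(p|u)_x\ge|p|-5\delta$ for both $u\in\{y,z\}$. Consequently, for $p,p'\in Q$ with $|p|\le|p'|$,
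\begin{equation}\label{e:aligned}
d(p',u)\le|u|-|p'|+10\delta,\qquad d(p,p')\le|p'|-|p|+12\delta.
\end{equation}

Suppose that $p,p'\in Q_w$ and $|p'|-|p|\ge M+c$. One of $y,z$ lies in $U(p',w)$, and $(y|z)_{p'}\ge r-|p'|\ge L$. By \eqref{e:U}, both $u\in\{y,z\}$ satisfy $(u|p'w)_{p'}\ge L-2\delta$, that is,
\[
d(p'w,u)\le d(p',u)-L+4\delta.
\]
Combining this with \eqref{e:aligned}, we get
\[
d(p,p')+L+d(p'w,u)\le|u|-|p|+26\delta\le d(p,u)+c.
\]
So $(p,y)$ and $(p,z)$ both cross the $w$-mark $(p',p'w)$. By \eqref{e:mark}, its depth is at least $d(p,p')+L-c\ge L+M$. Thus $y\sim_{p,w}z$, and $U(p,w)$ contains both or neither of $y,z$. This contradicts $p\in Q_w$.

By \eqref{e:aligned}, each $Q_w$ therefore has diameter at most $M+c+12\delta$. We may take
\[
\kappa=2(3L+1)\beta(L)+|W|\,\beta(M+c+12\delta).\qedhere
\]
\end{proof}

\section{Final remarks and questions}

Finite rank is used in Lemmas~\ref{l:car} and~\ref{l:thin} and in Theorem~\ref{t:cone}. We do not know whether local finiteness can replace it.

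\begin{Prob}
Is every coarse median group, with no assumption on the rank, quasi-isometric to a Helly graph?
\end{Prob}

Our construction gives no bound on the rank of the median algebra $(V(H),m)$. Such a bound would seem to require a sparse choice of splittings, like the choice of walls made for hyperbolic groups in Section~\ref{s:hyp}.

\begin{Prob}
Is every coarse median group of finite rank quasi-isometric to a finite-dimensional $\mathrm{CAT}(0)$ cube complex?
\end{Prob}

\end{document}
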